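# Lefschetz theorems and monodromy for the leaves of holomorphic foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lefschetz hyperplane theorem for the leaves of an arbitrary singular holomorphic foliation of codimension one, both for germs and on projective manifolds. Nothing is assumed about the singularities, and the leaves need not be closed. In particular the leaves, their holonomy groups and the monodromy can be read on a generic surface. A version with tubes in place of sections holds in every codimension. It shows that the monodromy along an ample invariant hypersurface is the global monodromy as soon as the leaves have dimension at least two. By contrast, the incompressibility of the leaves, known in the plane, fails in dimension three.

## 1. Introduction

Our purpose is to show that the leaves of a singular holomorphic foliation of codimension one obey the Lefschetz hyperplane theorem, in every dimension and whatever the singularities. This reduces the transverse structure of such a foliation to that of a foliation by curves on a surface.

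The starting point is the work of D. Marín and J.-F. Mattei on germs in $(\mathbb C^2,0)$. They were guided by Thom's view that the separatrices organize the topology. Under generic hypotheses they proved that the leaves are incompressible in the complement of the separatrices [MM1]. They then introduced the *monodromy*, the action of the fundamental group of this complement on the leaf space of its universal covering, and based on it a topological classification of generic germs [MM2].

That theory is two-dimensional. For the level sets of a function, the bridge to higher dimensions is the theorem of Lefschetz, in the forms due to Zariski, Hamm–Lê [HL] and Goresky–MacPherson [GM]. One is led to the following problem, which D. Cerveau raised for logarithmic foliations [Ce].

> **Question.** *Do the leaves of a holomorphic foliation satisfy the Lefschetz hyperplane theorem?*

The answer is classical for algebraic leaves. C. Simpson treated foliations defined by a holomorphic 1-form on a projective manifold [Si], and D. Rodríguez-Guzmán the generic leaves of logarithmic foliations [RG]. These results rely on a multivalued first integral. For germs, one knows that holomorphic first integrals extend from a plane section [MaMo], and so do separatrices in the non-dicritical case [CM]. We know of no result on the individual leaves of a general foliation. Such a leaf is neither closed nor of finite type, it accumulates on the singular set, and a Morse function has infinitely many critical points on it.

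Throughout, $\Sigma$ is a proper analytic subset containing the singular set of the foliation $\mathcal F$. It may be the singular set itself, or contain separatrices. Leaves are taken in the complement of $\Sigma$ and carry their manifold topology. A pair $(L,L')$ is *$k$-connected* if every map $(\mathbb D^j,\partial\mathbb D^j)\to(L,L')$ with $j\le k$ can be deformed into $L'$ relative to the boundary. Here $\mathbb D^j$ is the real disc. "Almost every" refers to Lebesgue measure.

**Theorem I.** *Let $\mathcal F$ be any germ of codimension one holomorphic foliation at $0\in\mathbb C^n$, and let $1\le c\le n-1$. Almost every polynomial map $s_0:(\mathbb C^n,0)\to(\mathbb C^c,0)$ of degree at most two has the following property. The origin has a fundamental system of neighborhoods $\mathcal U$, each given with a fibre $A=s_0^{-1}(t)$, such that $(L,L\cap A)$ is $(n-1-c)$-connected for all but finitely many leaves $L$ of $\mathcal F|_{\mathcal U\setminus\Sigma}$.*

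The value $t$ can be almost any point of a small ball, with $\mathcal U$ depending on $t$.

**Theorem II.** *Let $\mathcal F$ be any codimension one foliation on a projective manifold $X\subset\mathbb P^N$ of dimension $n$, and let $1\le c\le n-1$. For almost every linear section $A\subset X$ of codimension $c$, the pair $(L,L\cap A)$ is $(n-1-c)$-connected for all but finitely many leaves $L$ of $\mathcal F|_{X\setminus\Sigma}$. For each given leaf, this holds for almost every $A$.*

If the section is replaced by a tube around it, there is no restriction on the codimension, the section or the leaf.

**Theorem III.** *Let $\mathcal F$ be a singular holomorphic foliation with leaves of dimension $p$ on a projective manifold $X$. Let $\mathcal L$ be a line bundle with a metric of positive curvature, $s$ any section of $\mathcal L^{\oplus c}$, and $T=\{\|s\|<r\}$ with $r>0$. Then $(L,L\cap T)$ is $(p-c)$-connected for every leaf $L$ of $\mathcal F|_{X\setminus\Sigma}$.*

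**Corollary.** (a) *In Theorems I and II, leave aside the finitely many exceptional leaves. If $A$ is a surface, then $L\cap A$ is a single leaf of $\mathcal F|_A$, and it has the same holonomy group as $L$. In any covering of the complement of $\Sigma$, the leaves correspond bijectively and equivariantly to those of the preimage of $A$. If $\dim A\geq 3$, then $\pi_1(L\cap A)\simeq\pi_1(L)$.*

(b) *In Theorem III, let $c=1$, $2\le p<\dim X$, and let $\Sigma$ contain the hypersurface $S=\{s=0\}$. For every $r>0$, the inclusion $T\setminus\Sigma\subset X\setminus\Sigma$ induces an isomorphism of fundamental groups and a homeomorphism between the leaf spaces of the universal coverings, which conjugates the two monodromies.*

When $S$ is invariant, (b) is a global form of Thom's principle: arbitrarily thin neighborhoods of the separatrix carry the whole monodromy. The other half of the plane theory does not survive.

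**Proposition.** *There is a non-dicritical logarithmic germ in $(\mathbb C^3,0)$, with separatrix set $S$, such that for every bounded open neighborhood $\mathcal U$ of $0$ some leaf of $\mathcal F|_{\mathcal U\setminus S}$ is compressible in $\mathcal U\setminus S$.*

Theorem III comes from a version of the Morse-theoretic method of [AF, GM] that is uniform over all leaves. To pass from a tube to a section we need two further results, stated in Section 4. The Transversality Theorem controls the tangencies of a generic section with the leaves, including those that occur on the singular set. The Elimination Theorem provides a modification of the ambient space on which this control is possible. It is immediate for non-dicritical foliations when $\Sigma$ consists of the singular set and of invariant hypersurfaces. A reader interested in that case, which is the setting of [MM2], may skip Sections 6 and 7.

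We do not obtain a topological classification in dimension $n\geq3$, and we do not know whether Theorem II holds in higher codimension.

## 2. Preliminary notions

### 2.1. Tubes

We treat two situations together. In the *global* one, $X$ is projective and $\mathcal L$ has a metric of positive curvature $\gamma$. In the *local* one, $X$ is a small ball around $0\in\mathbb C^n$ and $\mathcal L$ is trivial, with $\|1\|=e^{-|z|^2}$ and curvature $\gamma$. Local estimates are understood over compact subsets of the ball.

Fix a section $s$ of $\mathcal L^{\oplus c}$ and put $A=\{s=0\}$. Fix also a tuple $g$ of sections of some $\mathcal L^{m}$ which generates the ideal of $\Sigma$ and satisfies $\|g\|\le1$. For $r>0$, $\lambda\ge0$ and $0<\theta<1/m$, consider on $X\setminus\Sigma$ the function
$$\rho=\log\big(r+\lambda\|g\|^\theta\big)-\log\|s\|,\tag{1}$$
equal to $+\infty$ on $A$.

The Levi form of the first term is at least $-\theta m\gamma$. That of the second equals $\gamma$ on the kernel of the differential of $[s]:X\setminus A\to\mathbb P^{c-1}$. Hence, *on a leaf of dimension $p$, the Levi form of $\rho$ is positive on a complex subspace of dimension $p-c+1$ at each point outside $A$.*

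### 2.2. Models

In the rest of this section $\mathcal F$ has codimension one. A *model* is a projective modification $\pi:X_1\to X$, with $X_1$ smooth, which is an isomorphism over $X\setminus\Sigma$ and on which the ideal of $\Sigma$ defines a divisor whose support $D$ has simple normal crossings.

A Hermitian metric on $T_{X_1}(-\log D)$ induces the *logarithmic metric* on $X\setminus\Sigma$. It dominates the metrics of $X_1$, a path of finite length cannot tend to $D$, and $d\log\|g\|$ is bounded for it.

Locally on $X_1$, the foliation is defined by a section $\omega_1$ of $\Omega^1(\log D)$ whose zero set $Z\subset D$ has codimension at least two.

**Definition 2.2.1.** The model is *tame* if every prime divisor over $X_1$ whose centre lies in $Z$ is invariant by the foliation.

Let $q:X'\to X_1$ be a projective modification which is an isomorphism outside $Z$, on which the ideal of coefficients of $\omega_1$ is invertible, and such that $X'$ is smooth and $D'=q^{-1}(D)$ has simple normal crossings. Put $\pi'=\pi\circ q$. Dividing $q^*\omega_1$ by a generator of this ideal gives a nowhere vanishing section $\eta$ of $q^*\Omega^1_{X_1}(\log D)$.

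### 2.3. Critical points and contracting fields

A point $y\in\pi'^{-1}(A)$ is *critical* if, for some $a\in\mathbb C^c\setminus\{0\}$, the covector $\pi'^*\sum a_i\,ds_i$ is a multiple of $\eta(y)$ in $q^*\Omega^1_{X_1}(\log D)$. The critical points form a closed analytic set $Y$.

A *contracting field* is a smooth real vector field $R$, tangent to $\mathcal F$ on an open subset of $X\setminus\Sigma$, such that for some constant $C$
$$R\,\|s\|\le-\tfrac12\|s\|,\qquad |R|_{\log}\le C\|s\|.$$

**Lemma 2.3.1.** *Every compact subset of $\pi'^{-1}(A)\setminus Y$ has a neighborhood in $X'$ on which, outside $D'$, there is a contracting field.*

*Proof.* Near a non-critical point, $ds$ maps $\ker\eta$ onto $\mathbb C^c$. So there are sections $V_j$ of $\ker\eta\subset q^*T_{X_1}(-\log D)$ with $ds_i(V_j)=\delta_{ij}$. The real field associated with $-\sum s_jV_j$ is contracting near the point. Glue these fields by a partition of unity. ∎

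The trajectory of $x$ has length at most $2C\|s(x)\|$. As long as it stays in the domain of $R$, it therefore converges, in its leaf, to a point of $A$, and the flow extends continuously to time $+\infty$. If $\theta$ is small, every function (1) increases along the trajectories.

## 3. Deformations inside the leaves

### 3.1. A uniform pushing lemma

**Lemma 3.1.1.** *Let $M$ carry a regular holomorphic foliation. Let $\psi$ be a smooth function whose Levi form along the leaves is everywhere positive on a complex subspace of dimension $k+1$. Let $K\subset O\subset M$, with $K$ compact and $O$ open. Then there is $\nu>0$ with the following property. For every leaf $L$, every map $f:\mathbb D^k\to L$ and every $\tau>0$, there is a homotopy in $L$ from $f$ to a map $f_1$, which moves only points of $O$ and keeps them in $O$, such that*
$$\psi\circ f_1\ge\psi\circ f-\tau\ \text{ everywhere},\qquad\psi\circ f_1\ge\psi\circ f+\nu\ \text{ on }f^{-1}(K).$$

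*Proof.* In holomorphic coordinates on a leaf, the real Hessian of $\psi$ is positive on a real subspace of dimension $k+1$. So we can cover $K$ by finitely many foliated charts $O_1,\dots,O_l\subset O$ in each of which $\psi$ is uniformly convex with respect to some variables $u\in\mathbb R^{k+1}$ along the plaques. Choose cut-off functions $\chi_i$, supported in $O_i$, such that the interiors of the sets $\{\chi_i=1\}$ cover $K$.

In $O_i$, the set $C_i=\{\nabla_u\psi=0\}$ meets each plaque in a submanifold of codimension $k+1$. Outside $C_i$ consider the field $\chi_i\nabla_u\psi/|\nabla_u\psi|$. By convexity, $|\nabla_u\psi|$ grows at least linearly with the arc length along its trajectories. Thus they never reach $C_i$, and along a trajectory of length $\ell$ the function $\psi$ increases by at least a fixed multiple of $\ell^2$.

For $i=1,\dots,l$ in turn, do the following. Perturb the map in $O_i$ so that it avoids $C_i\cap\operatorname{supp}\chi_i$. This is possible by general position, because only finitely many plaques are involved. Then apply the flow for time one. The perturbations can be as small as we like, which gives the first inequality.

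Fix a Riemannian metric on $M$. Choose $a>0$ such that each ball of radius $a$ centred on $K$ lies in some $\{\chi_i=1\}$, and such that trajectories of duration one in these sets have length at least $a$. For a point of $K$, the $l$ trajectories must have total length at least $a/2$. Otherwise the point would stay in such a ball during the whole process, and the $i$-th trajectory would be too short. So one trajectory has length at least $a/2l$, and this gives $\nu$. ∎

### 3.2. Shrinking a tube

Let $U\subset\{\|s\|<\delta\}\setminus\Sigma$ be open. A *confinement* of $U$ consists of subsets $E\subset O_1\subset O$ of a model, with $E$ compact and $O_1,O$ open, and of a homotopy $h_t:U\to U$ starting at the identity. We require that:

- $(O\cap\{\|s\|<\delta\})\setminus D\subset U$;
- $h_t$ moves points forward along the trajectories of a contracting field, or not at all;
- $h_1(U)\subset A\cup E$ and $h_t(O_1\cap U)\subset O$.

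The *trivial confinement*, available in the global situation for foliations of any codimension, is $U=X\setminus\Sigma$, $\delta=\infty$, $E=O=X$, $h_t=\mathrm{id}$.

**Lemma 3.2.1.** *Let $U$ have a confinement, let $L$ be a leaf of $\mathcal F|_U$ of dimension $p$, and let $f:\mathbb D^k\to L$ with $k\le p-c$. Let $r_0>0$. Assume that $f(\partial\mathbb D^k)\subset A$, or that the confinement is trivial and $\|s\|<r_0$ on $f(\partial\mathbb D^k)$. Then $f$ is homotopic in $L$, relative to the boundary, to a map with image in $\{\|s\|<r_0\}\cap(A\cup E)$.*

*If the image of $f$ is in $A\cup E$, then the points that do not end on $A$ stay in $O$ during the homotopy.*

*Proof.* Choose $r,\lambda_0,\sigma>0$ such that $\|s\|<r$ on $f(\partial\mathbb D^k)$, $\|s\|<\lambda_0$ on $f(\mathbb D^k)$, and
$$r+\sigma\lambda_0<r_0,\qquad r+\sigma\lambda_0+\lambda_0<\delta.$$
Take $\theta$ so small that $\|s\|<\lambda_0\|g\|^\theta$ on $f(\mathbb D^k)$ and that $h_t$ does not decrease the functions (1). For $0\le\lambda\le\lambda_0$ put
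$$\rho_\lambda=\log\big(r+\sigma(\lambda_0-\lambda)+\lambda\|g\|^\theta\big)-\log\|s\|.$$

Call a homotopy *admissible* if it is a finite succession of homotopies $h_t$ and of homotopies, relative to the boundary, that move only points of $O_1\setminus A$ and keep them there. Let $\Lambda$ be the set of $\lambda$ such that an admissible homotopy takes $f$ into $\{\rho_\lambda>0\}$. It is open and contains $\lambda_0$. We show that $\mu=\inf\Lambda$ belongs to $\Lambda$, so that $\mu=0$.

For small $\nu_0>0$, the set
$$K=E\cap\{\|g\|^\theta\ge\sigma/2,\ |\rho_\mu|\le\nu_0\}$$
is compact in $U\setminus A$ and misses $f(\partial\mathbb D^k)$. Apply Lemma 3.1.1 to $\rho_\mu$, to $K$ and to a small neighborhood of $K$, and let $\nu\le\nu_0$ be the resulting constant.

Take $\lambda\in\Lambda$ so close to $\mu$ that $|\rho_\lambda-\rho_\mu|<\nu$ outside $A$. Take a deformation $f'$ of $f$ with $\rho_\lambda>0$. Applying $h$, we may assume that its image is in $A\cup E$. On this image $\rho_\mu>-\nu$. A point of the image outside $K$ satisfies either $\rho_\mu\ge\nu_0$, or $\|g\|^\theta\le\sigma/2$, and in the second case $\rho_\mu\ge\rho_\lambda>0$. So $\rho_\mu$ has a positive lower bound on these points. Lemma 3.1.1, with $\tau$ smaller than this bound, deforms $f'$ into $\{\rho_\mu>0\}$. Hence $\mu\in\Lambda$.

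Since $\rho_0>0$ implies $\|s\|<r_0$, a last application of $h$ gives the required map. Admissible homotopies fix the points that have reached $A$, and keep in $O$ the points starting in $E$ that never reach $A$. This gives the last assertion. ∎

## 4. Statements and proofs of Theorems I, II and III

Theorem III is Lemma 3.2.1 for the trivial confinement. Theorems I and II rest on the next two statements, proved in Sections 5 and 7.

**Theorem 4.0.1 (of transversality).** *Let $X_1$ be a tame model. Let $\mathcal S$ be a finite dimensional space of sections of $\mathcal L$ which generates the 1-jets at each point of an open set $X^\circ\subset X$. For almost every $s\in\mathcal S^c$, the following holds over $X^\circ$.*

1. *The set $\pi'(Y)$ is discrete.*
2. *The set $Y$ does not meet $q^{-1}(Z)$, so that it can be viewed in $X_1$. Near $Y$ the foliation is regular, leaves no component of $D$ invariant, and has a holomorphic first integral $u$ with $du\neq0$ and $u|_Y=0$.*

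*Moreover, for a given leaf $L$ and almost every $s$, the plaques of $\{u=0\}$ through the points of $Y$ do not meet $L$.*

**Theorem 4.0.2 (of elimination).** *In both the local and the global situation, every codimension one foliation has a tame model.*

### 4.1. The local neighborhoods

Fix a tame model. The polynomials of degree at most two vanishing at $0$ generate the 1-jets outside $0$. So for almost every $s_0$ the analytic set $\pi'(Y)$ of $s_0$ is discrete outside $0$, hence finite near $0$. By Fubini's theorem we may also assume that $s_0-t$ satisfies Theorem 4.0.1 on the whole ball for almost every $t$.

Take $\varepsilon$ small, so that $s_0$ has no critical point over the shell $\varepsilon\le|z|\le5\varepsilon$. By compactness, for small $\delta$ the fields $V_j$ of Lemma 2.3.1, glued by a partition of unity, exist over the part of the shell where $|s_0|\le 4\delta$. Take $|t|<\delta$ generic and put $s=s_0-t$. Then $R_t=-\sum s_jV_j$ is contracting on the part of the shell where $\|s\|<\delta$. We may assume that its trajectories have length less than $\varepsilon/10$. Let $\ell(z)\in A$ be the limit of the trajectory of $z$, and define
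$$U=\big\{z\notin\Sigma:\ \|s\|<\delta,\ \text{and } |z|\le2\varepsilon\ \text{ or }\ \big(2\varepsilon<|z|<4\varepsilon,\ |\ell(z)|<3\varepsilon\big)\big\}.$$

This set is open and contains $\{\|s\|<\delta,\ |z|<2.9\,\varepsilon\}\setminus\Sigma$. So $U=\mathcal U\setminus\Sigma$ for an arbitrarily small neighborhood $\mathcal U$ of $0$. Follow $R_t$ for a time which is $0$ for $|z|\le2\varepsilon$, infinite for $|z|\ge2.2\,\varepsilon$, and continuous with values in $[0,\infty]$. This defines a confinement of $U$, with $E$, $O_1$, $O$ the preimages of the balls of radii $2.4\,\varepsilon$, $2.5\,\varepsilon$, $2.7\,\varepsilon$. The relevant critical set $Y$ is compact and lies over $|z|<\varepsilon$.

In the global situation we take $\mathcal L=\mathcal O(1)$, a generic $s$, and $U=X\setminus\Sigma$ with its trivial confinement.

### 4.2. Proof of Theorems I and II

Let $B\subset X_1$ be a finite union of small flow boxes centred on $Y$, with $u$ defined near $\overline B$ and $B\setminus D\subset U$. The set $\{u=0\}\cap B$ consists of finitely many plaques, and each remains connected when $D$ is removed. So only finitely many leaves of $\mathcal F|_U$ meet it. By the last assertion of Theorem 4.0.1, a given leaf is not among them for almost every $s$.

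Let $L$ be any other leaf, and let $f:(\mathbb D^k,\partial\mathbb D^k)\to(L,L\cap A)$ with $k\le n-1-c$.

*First step.* Choose neighborhoods $B_0\Subset B_1\Subset\dots\Subset B_5=B$ of $Y$. By Lemma 2.3.1, for small $\delta_1$ there is a contracting field $R$ on $(U\cap\{\|s\|<\delta_1\})\setminus\overline{B_0}$. In the local situation we take it equal to $R_t$ for $|z|\geq 3\varepsilon/2$, so that its trajectories stay in $U$. We take $\delta_1$ so small that the trajectories are shorter than the distances between the successive boundaries $\partial B_i$.

Follow $R$ for a time which is $0$ on $B_1$ and infinite outside $B_2$. This gives a confinement of $U\cap\{\|s\|<\delta_1\}$, with $E=\overline{B_3}$, $O_1=B_4$ and $O=B$.

By Lemma 3.2.1 for the confinement of $U$, we may assume that $\|s\|<\delta_1$ on the image of $f$. Applying the homotopy of the new confinement, we may also assume that this image lies in $A\cup E$.

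*Second step.* Since $L$ does not meet $\{u=0\}\cap B$, compactness gives $u_0>0$ such that $|u\circ f|\ge u_0$ on $f^{-1}(E)$. There is no critical point in $\overline B\cap\{|u|\ge u_0\}$. So for small $\delta_2$ there is a contracting field $R'$ near $\overline B\cap\{|u|\ge u_0,\ \|s\|\le\delta_2\}$ whose trajectories starting in $E$ stay in $B$.

Apply Lemma 3.2.1 for the new confinement, with $r_0=\delta_2$. The points that do not end on $A$ have moved inside $B$ along the leaves, so their value of $u$ has not changed. They now lie in $E\cap\{|u|\ge u_0,\ \|s\|<\delta_2\}$. The flow of $R'$ takes them to $A$ and fixes the points of $A$. This deforms $f$ into $L\cap A$, relative to the boundary. ∎

### 4.3. Proof of the Corollary

If $(L,L')$ is 1-connected, then $L'$ is non-empty and connected, $\pi_1(L')\to\pi_1(L)$ is onto, and the preimage of $L'$ in any connected covering of $L$ is connected. If the pair is 2-connected, the map on $\pi_1$ is bijective. This gives (a).

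For (b), apply Theorem III first to the foliation with the single leaf $X\setminus\Sigma$. Since $\dim X\ge3$, we get $\pi_1(T\setminus\Sigma)\simeq\pi_1(X\setminus\Sigma)$. Applied to $\mathcal F$, the theorem shows that the equivariant map between the leaf spaces of the universal coverings is bijective. This map is continuous and open. ∎

### 4.4. Proof of the Proposition

The mechanism is the one behind the invariants of Bieri and Renz [BR] for a product of two free groups.

Take $a_1,b_1,a_2,b_2\in\mathbb C$ with positive real parts and negative imaginary parts, which together with $1$ are linearly independent over $\mathbb Q$. Put $x_1=x/z$, $x_2=y/z$ and $h_i=a_i\log x_i+b_i\log(1-x_i)$. Let $\mathcal F$ be defined by $dz/z+dh_1+dh_2$, and let $S=\{xyz(x-z)(y-z)=0\}$. Every divisor over $S$ carries a non-zero residue, so $\mathcal F$ is non-dicritical.

Let $\Delta$ be the universal covering of $\mathbb C\setminus\{0,1\}$. In the universal covering of $\mathbb C^3\setminus S$, the equation $\log z=\kappa-h_1-h_2$, with $\kappa\in\mathbb R$, defines a leaf isomorphic to $\Delta\times\Delta$. Let $I\subset\Delta$ be the lift of $(0,1)$ on which the logarithms are real. On $I\times I$ we have $|z|\ge e^\kappa$. Choose $\kappa$ so large that $I\times I$ projects outside $\mathcal U$.

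Define a path $l:\mathbb R\to\Delta$, with $l(0)\in I$, by lifting $\frac12e^{2i\pi t}$ for $t\ge0$ and $1-\frac12e^{2i\pi|t|}$ for $t\le0$. It meets $I$ once, transversally, and $\operatorname{Re}h_i(l(t))\to+\infty$ as $|t|\to\infty$. For large $N$, the boundary of $l([-N,N])^2$ therefore projects to a loop in a ball contained in $\mathcal U$.

This loop is null-homotopic in $\mathbb C^3\setminus S$. By homogeneity it is null-homotopic in the complement of $S$ in that ball. But its lift has linking number $\pm1$ with $I\times I$ in $\Delta\times\Delta$. So it is not null-homotopic in its leaf of $\mathcal F|_{\mathcal U\setminus S}$. ∎

## 5. Proof of Transversality Theorem 4.0.1

### 5.1. The conormal variety

Let $\widehat C$ be the set of pairs $(y,\xi)$, with $y\in X'$ and $\xi\in T^*_{\pi'(y)}X$, such that $\pi'^*\xi=\lambda\,\eta(y)$ in $q^*\Omega^1_{X_1}(\log D)$ for some $\lambda\in\mathbb C$. Its image $C\subset T^*X$ is analytic, since $\pi'$ is proper. Choose Whitney stratifications such that each stratum of $\widehat C$ maps submersively onto a stratum of $C$ and lies over a single stratum of $D'$.

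Let $\alpha$ be the Liouville form of $T^*X$, and view $\eta$ as an integrable logarithmic form on $X'$. Consider a stratum of $\widehat C$. Where $\lambda=0$, the pull-back of $\alpha$ vanishes. Where $\lambda\ne0$, the residues of $\eta$ vanish, so $\eta$ restricts to an integrable holomorphic form on the stratum, and the pull-back of $\alpha$ is $\lambda$ times this form.

Hence $\alpha\wedge d\alpha=0$ on every stratum of $C$. The kernel of $\alpha$ on a stratum is then isotropic for the symplectic form $d\alpha$. Therefore
$$\dim C\le n+1,$$
and $\alpha$ does not vanish identically on a stratum of dimension $n+1$.

The critical points come from the solutions $([a],x,\xi)\in\mathbb P^{c-1}\times C$ of
$$s(x)=0,\qquad\sum a_i\,ds_i(x)=\xi,$$
where $a$ is taken in an affine chart. Over $X^\circ$ these are $c+n$ independent conditions on $s$. For $(x,\xi)$ in a submanifold $C_1\subset C$, the solutions $(s,[a],x,\xi)$ thus form a manifold of dimension $\dim\mathcal S^c+\dim C_1-n-1$.

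By Sard's theorem, for almost every $s$ the solutions are isolated, and they lie in strata of dimension $n+1$ at points where $\alpha\ne0$. This proves assertion 1.

### 5.2. Regularity at the critical points

**Lemma 5.2.1.** *Let $\eta$ be an integrable logarithmic form near $y\in X'$. Let $W$ be a smooth curve through $y$, contained in all the components of $D'$ through $y$. Assume that the residues of $\eta$ vanish on $W$ and that $\eta|_W$ does not vanish at $y$. Then $\eta$ is holomorphic at $y$, and none of these components is invariant.*

*Proof.* Take coordinates $(w,v_1,\dots,v_{n-1})$ with $W=\{v=0\}$, in which the components of $D'$ are among the $\{v_i=0\}$. Normalize $\eta$ by $\eta(\partial_w)=1$. Integrability then reads $d\eta=\eta\wedge L_{\partial_w}\eta$.

Let $\mathcal E=\sum v_i\partial_{v_i}$ and $e=\eta(\mathcal E)$. The function $e$ vanishes on $W$. The field $\zeta=\mathcal E-e\,\partial_w$ is tangent to the foliation, and $L_\zeta\eta=-(\partial_we)\,\eta$. So the residue $a$ of $\eta$ along a component $\{v_i=0\}$ satisfies
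$$\mathcal Ea=e\,\partial_wa-(\partial_we)\,a.$$
If $a$ had finite order $j\ge1$ along $W$, the left side would have order $j$ and the right side order greater than $j$. Hence $a=0$, and $\eta$ is holomorphic. The components are not invariant, because they are tangent to $\partial_w$. ∎

Fix a solution $([a],x,\xi)$ and let $Y_0=\{y:(y,\xi)\in\widehat C\}$, a compact set. The sets $Y_0$ of distinct solutions are disjoint, since a common point would give a line of solutions.

Choose a small curve $\Gamma\subset C$ through $(x,\xi)$, with parameter $\tau$, on which $\alpha\ne0$. It projects to an immersed curve of $X$. So its preimage $\widehat\Gamma\subset\widehat C$ can be viewed as an analytic subset of $X'$. The strata of $\widehat\Gamma$ are submersive over $\Gamma$. Thus through each $y\in Y_0$ there is a section $W$ of $\widehat\Gamma\to\Gamma$ contained in a stratum.

On $W$ we have $\lambda\ne0$, and Lemma 5.2.1 applies. The foliation is therefore regular at $y$, and no component of $D'$ through $y$ is invariant. Since the model is tame and $q^{-1}(Z)$ is a divisor, $y\notin q^{-1}(Z)$.

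### 5.3. The first integral

Let $u_y$ be a submersive first integral near $y\in Y_0$. It is a coordinate on $W$. It is locally constant on the fibres of $\tau:\widehat\Gamma\to\Gamma$, because $\eta=\lambda^{-1}\pi'^*\xi$ there and $\pi'$ is constant on each fibre.

By Thom's first isotopy lemma, $\widehat\Gamma$ is topologically a product over $\Gamma$. So near $y$ the function $u_y|_{\widehat\Gamma}$ depends only on $\tau$. There is consequently a unique germ of first integral at $y$ which equals $\tau$ on $\widehat\Gamma$. By uniqueness these germs glue along $Y_0$, and this proves assertion 2.

Finally, let $L$ be a given leaf. Let $L'$ be the leaf containing $L$ in the open subset of $X_1\setminus Z$ where the foliation is regular. The part of $\widehat C$ lying over $L'$ is a countable union of manifolds on which $\alpha$ vanishes. Its image in $C$ is a countable union of isotropic manifolds, which have dimension at most $n$. By the count in 5.1, $Y\cap L'=\emptyset$ for almost every $s$. ∎

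## 6. Differential forms on a valued field

This section prepares the proof of the Elimination Theorem, and no ambient space appears in it. Its result is close to the truncated local uniformization of Cano and Fernández-Duque [CF], who treat rational valuations of rank one by explicit blow-ups. We use instead the Kähler seminorm, studied by Temkin [Te2], and an induction on immediate extensions in the manner of Kedlaya [Ke].

### 6.1. The Kähler seminorm

Let $K$ be a finitely generated extension of the fraction field of $\mathbb C\{z_1,\dots,z_m\}$, with $m\ge0$, and let $y=(y_j)$ be a transcendence basis. We denote by $\Omega_K$ the $K$-vector space with basis $dz_i,dy_j$, with its natural derivation.

Let $|\cdot|$ be a non-trivial non-archimedean absolute value on $K$, trivial on $\mathbb C$ and at most $1$ on $\mathbb C\{z\}$. The seminorm $\|\omega\|$ of a $j$-form is the infimum of $\max|a_i|$ over all expressions
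$$\omega=\sum_i a_i\,d\log f_{i1}\wedge\dots\wedge d\log f_{ij}.$$
On 1-forms it is the largest seminorm with $\|df\|\le|f|$ for all $f$. We have $\|d\omega\|\le\|\omega\|$. Using almost orthogonal bases in the separated completion, we also get, for 1-forms,
$$\|\omega_1\wedge\dots\wedge\omega_j\wedge\beta\|=\|\omega_1\wedge\dots\wedge\omega_j\|\cdot\operatorname{dist}\big(\beta,\textstyle\sum K\omega_i\big).\tag{2}$$

*An algebraic extension changes the seminorm only by extension of scalars.* It suffices to check $\|df\|\le|f|$ for the extended seminorm. Since $d$ extends by continuity, we may suppose the base field complete and the extension finite. In residue characteristic zero, such an extension is a tower of unramified and radical extensions. Each has a generator $\vartheta$ whose powers form an orthogonal basis and which satisfies $\|d\vartheta\|\le|\vartheta|$. The claim follows.

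We next remove the convergent series. Let $P=\{f\in\mathbb C\{z\}:|f|<1\}$. After a linear change of variables, $\mathbb C\{z\}/P$ is a finite extension of $\mathbb C\{z_1,\dots,z_d\}$. The fraction field $k_0$ of the latter ring is trivially valued. By Weierstrass division, each $f\in\mathbb C\{z\}$ is a $P$-adic limit of polynomials in $z_{d+1},\dots,z_m$ over $\mathbb C\{z_1,\dots,z_d\}$, and the derivatives converge as well. So $K_1=k_0(z_{d+1},\dots,z_m,y)$ is dense in $\operatorname{Frac}(\mathbb C\{z\})(y)$, with the same seminorm. The same then holds for $\overline{K_1}\subset\overline K$.

Choose elements $w_j\in K_1$ of absolute value one whose residues form a transcendence basis of the residue field over $k_0$. Choose elements $t_i\in K_1$ whose absolute values form a $\mathbb Q$-basis of the value group tensored with $\mathbb Q$. Let $e_1,\dots,e_l$ be the forms
$$dz_1,\dots,dz_d,\qquad dw_j,\qquad d\log t_i.$$
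Denote by $V$ their span over the field under consideration.

**Proposition 6.1.1.** *If a 1-form satisfies $\|\omega\wedge d\omega\|<\|\omega\|^2$, then $\operatorname{dist}(\omega,V)<\|\omega\|$.*

By (2), the statement descends through algebraic extensions. As the inequalities are strict, it passes from a dense subfield to the whole field. So it suffices to prove it for $\overline{K_1}$.

Let $k$ be the algebraic closure of $k_0(w)$, and $L_0$ that of $k(t)$. The field $\overline{K_1}$ is reached from $L_0$ by finitely many steps $L\subset L(y)\subset\overline{L(y)}$, none of which changes the residue field or the value group.

A complete field of residue characteristic zero, with algebraically closed residue field and divisible value group, is algebraically closed. So $L(y)$ is dense in $\overline{L(y)}$, and the finite sums $\sum c_\gamma t^\gamma$, with $c_\gamma\in k$ and rational exponents, are dense in $L_0$. On such sums, the norm making the $e_i$ orthonormal satisfies $\|df\|\le|f|$. Hence the $e_i$ are an orthonormal basis of $\Omega_{L_0}$, and the proposition is trivial for $L_0$.

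### 6.2. One step

Consider a step $L\subset L(y)$, and let $r=\inf_{a\in L}|y-a|$. This infimum is not attained. Limits below are taken over $a\in L$ with $|y-a|\to r$. For $f\in L(y)$ we eventually have $|f(a)|=|f|$. So the pull-back $\omega_a$ of a form by $y\mapsto a$ satisfies
$$\limsup\|\omega_a\|\le\|\omega\|.\tag{3}$$
In particular $\Omega_L\to\Omega_{L(y)}$ is isometric.

Geometric series show that $L[y]$ is dense in $L(y)$. We may therefore work with forms that are polynomial in $y$. If $r=0$, then $\|\omega-\omega_a\|\to0$ for such forms, and all our statements pass from $L$ to $L(y)$. Assume from now on that $r>0$.

Let a prime denote the Lie derivative along $\partial=\partial/\partial y$. Factoring $f$ into linear factors gives
$$|f'|<|f|/r\qquad\text{for }f\in L(y)^*.\tag{4}$$
Hence $i_\partial$ and the derivative of forms have operator norm at most $1/r$. For a polynomial 1-form with $B=\omega(\partial)$, Taylor's formula is the finite sum
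$$\omega_a=\sum_j\frac{(a-y)^j}{j!}\big(\omega^{(j)}+B^{(j)}\,d(a-y)\big).$$
It gives
$$\limsup\|\omega-\omega_a\|\le r\max\big(\|\omega'\|,|B|\big).\tag{5}$$

### 6.3. A twisted Poincaré lemma

Let $V_0$ be the $k$-span of the $e_i$.

**Lemma 6.3.1.** *Let $\beta\in V_0$ be closed and let $\nabla=d+\beta\wedge$. In any field of the tower, $\|\nabla\omega\|<\|\omega\|$ implies $\operatorname{dist}(\omega,V)<\|\omega\|$.*

*Proof.* Let $\lambda_i$ be the coefficient of $d\log t_i$ in $\beta$, so that $d\lambda_i=0$. Put $V_*=t^{-\lambda}V_0$ if the vector $\lambda$ is rational, and $V_*=0$ otherwise. We first prove by induction along the tower:

*If $\|\nabla\omega\|<\delta$, then $\omega$ is at distance less than $\delta$ from some $\nabla f+\omega_*$ with $\omega_*\in V_*$.*

In $L_0$ we may assume that $\omega=\sum t^\gamma\omega_\gamma$ with $\omega_\gamma\in V_0$. The terms with $|t^\gamma|\ge\delta$ are $\nabla$-closed. If $\gamma_i+\lambda_i\ne0$ for some $i$, such a term is $\nabla$-exact. Indeed, for $\mathcal E=t_i\partial/\partial t_i$, the operator $\nabla i_{\mathcal E}+i_{\mathcal E}\nabla$ multiplies it by $\gamma_i+\lambda_i$. The remaining term lies in $V_*$.

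In $L(y)$, subtracting $\nabla$ of a primitive of the polynomial $B$ reduces us to $B=0$. Then $\omega'=i_\partial\nabla\omega$, so $r\|\omega'\|<\delta$. By (3) and (5), we can replace $\omega$ by some $\omega_a$ and apply the induction hypothesis.

Now take $\delta=\|\omega\|$. If $f\neq0$, write $f=ct^\gamma+f_1$ with $c\in k^*$ and $|f_1|<|f|$. If $\gamma=-\lambda$, absorb $\nabla(ct^\gamma)$ into $\omega_*$ and replace $f$ by $f_1$. We may thus assume that $f=0$, in which case we are done, or that $\gamma\ne-\lambda$.

In the latter case $\nabla(ct^\gamma)$ lies in $V$ and has norm $|f|$, which differs from $\|\omega_*\|$. So $\nabla(ct^\gamma)+\omega_*\in V$ has norm at least $|f|$. Its distance to $\omega$ is less than $\max(|f|,\|\omega\|)$. This forces $|f|\le\|\omega\|$ and proves the lemma. ∎

### 6.4. Proof of Proposition 6.1.1

Assume the proposition for $L$. Let $\omega$ be a polynomial form on $L(y)$ satisfying the hypothesis, and put $\mu=\|\omega\|$. The sequence $r^j\|\omega^{(j)}\|$ is non-increasing and eventually zero. Let $N$ be the last index for which it equals $\mu$. Contracting $\omega\wedge d\omega$ with $\partial$ gives
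$$\|\omega\wedge\omega'-B\,d\omega-\omega\wedge dB\|<\mu^2/r.\tag{6}$$

**Sub-Lemma 6.4.1.** *If $N\ge1$, then $\|(\omega\wedge\omega')^{(2N-2)}\|=\mu^2r^{1-2N}$.*

*Proof.* In Leibniz's formula, the terms containing a derivative of order greater than $N$ have norm less than $\mu^2r^{1-2N}$. The others add up to
$$\Big[\tbinom{2N-2}{N-1}-\tbinom{2N-2}{N}\Big]\,\omega^{(N-1)}\wedge\omega^{(N)},$$
and the integer in brackets is not zero.

If the sub-lemma failed, (2) would give $h\in L(y)$ with $\|\omega^{(N-1)}-h\omega^{(N)}\|<\mu r^{1-N}$. Then $|h|=r$. Differentiating,
$$\|\omega^{(N)}-h'\omega^{(N)}-h\omega^{(N+1)}\|<\mu r^{-N}.$$
Here $|h'|<1$ by (4), and $\|h\omega^{(N+1)}\|<\mu r^{-N}$. This contradicts $\|\omega^{(N)}\|=\mu r^{-N}$. ∎

We always have $r|B|\le\mu$, and we distinguish two cases.

*First case: $r|B|<\mu$.* By (6), $\|\omega\wedge\omega'\|<\mu^2/r$. The sub-lemma then forces $N=0$. By (3) and (5), some $\omega_a$ satisfies $\|\omega-\omega_a\|<\mu$ and $\|\omega_a\wedge d\omega_a\|<\mu^2$. The induction hypothesis applies to $\omega_a$ and gives the result.

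*Second case: $r|B|=\mu$.* Dividing by $B$ and approximating again by a polynomial form, we may assume that $B=1$ and $\mu=r$. Differentiating (6) gives
$$\|(\omega\wedge\omega')^{(j)}-d\omega^{(j)}\|<r^{1-j}\qquad(j\ge0).\tag{7}$$

Suppose $N\ge3$. Then $j=2N-2$ exceeds $N$, so $\|d\omega^{(j)}\|<r^{1-j}$. Now (7) contradicts the sub-lemma.

Suppose $N=2$. Then $\|\omega'\|=1$ and $\|\omega''\|=1/r$, and (7) for $j=2$ gives
$$\|d\omega''-\omega'\wedge\omega''\|<1/r.$$
So $\omega''$ satisfies the hypothesis of the proposition. It has no term in $dy$, so the first case applies to it. Thus $\omega''=\sum c_ie_i$ up to a form of norm less than $1/r$, and we may assume $|c_1|=1/r$.

Every non-zero function $f$ satisfies $\operatorname{dist}(df,V)<|f|$, because it is approximated by a monomial $ct^\gamma$. Hence $d\omega''$, and with it $\omega'\wedge\omega''$, is at distance less than $1/r$ from $\Lambda^2V$. Taking the wedge product with $e_2\wedge\dots\wedge e_l$ and using (2), we get $\operatorname{dist}(\omega',V)<1$. Differentiating and using (4) gives $\|\omega''\|<1/r$, a contradiction.

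So $N\le1$. Then $\|\omega'\|\le1$, and (7) for $j=1$ gives $\|d\omega'\|<1$. By Lemma 6.3.1 with $\nabla=d$, there is $\beta\in V_0$ with $\|\omega'-\beta\|<1$; we take $\beta=0$ if $\|\omega'\|<1$. The form $d\beta$ lies in $\Lambda^2V_0$ and has norm less than $1$, so it is zero. Finally (7) for $j=0$ gives $\|d\omega+\beta\wedge\omega\|<\mu$, and Lemma 6.3.1 concludes the proof. ∎

## 7. Proof of Elimination Theorem 4.0.2

We now regard $X$ as a scheme. It is the given projective variety, or $\operatorname{Spec}\mathbb C\{z\}$ in the local situation. Differentials are those of 6.1, and points need not be closed. We write $\Omega_x(\log D)$ for the stalk of logarithmic 1-forms at a point $x$ of a model, and $\overline x$ for the closure of $x$.

We use principalization [Hi, Te1] in the following form. An ideal containing a power of the ideal $I$ of $\Sigma$ becomes invertible on some model, and any two models are dominated by a third. "On high models" means on all models dominating a suitable one.

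### 7.1. Controlled points

A point $x$ of a model is *controlled* if $\mathcal F$ is defined by some $\omega\in\Omega_x(\log D)$ with $d\omega=\omega\wedge\beta$, where one of the following holds:

- (a) $\beta\in\Omega_x(\log D)$, and its residues at $x$ are complex numbers with non-negative real parts;
- (b) $\beta-d(1/h)\in\Omega_x(\log D)$ for some non-zero $h\in\mathfrak m_x$.

Under pull-back, the new residues are combinations of the old ones with non-negative integer coefficients. So every point above a controlled point is controlled. If $x$ is controlled, so are the points of a dense open subset of $\overline x$.

**Lemma 7.1.1.** *A model all of whose points are controlled is tame.*

*Proof.* Let $F=\{t=0\}$ be a non-invariant prime divisor with centre $x\in Z$. The form $\omega$ vanishes at $x$ as a logarithmic form. So at the generic point of $F$ we have $\omega=t^j\omega_F$, with $j\ge1$, $\omega_F$ holomorphic and $dt\wedge\omega_F\ne0$ on $F$. The form
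$$d\omega_F=\omega_F\wedge(\beta+j\,d\log t)$$
must be holomorphic along $F$. In case (b) it has a pole of order at least two. In case (a) it has a non-zero residue, because $\operatorname{Re}(\operatorname{res}_F\beta+j)>0$. Both are contradictions. ∎

If $\xi$ is a derivation with $\omega(\xi)=1$, integrability gives
$$d\omega=\omega\wedge L_\xi\omega,\qquad d(L_\xi\omega)=\omega\wedge L_\xi^2\omega.\tag{8}$$

**Lemma 7.1.2.** *Let $\omega\in\Omega_x(\log D)$ define $\mathcal F$. If $\omega$ has a non-zero residue at $x$, or has zero residues and a non-zero restriction to $\overline x$, then $x$ is controlled.*

*Proof.* In the first case, let $\{t_1=0\}$ carry a non-zero residue and take $\xi=t_1\partial/\partial t_1$. After division by a unit, $\omega(\xi)=1$, and $L_\xi\omega\in t_1\Omega_x(\log D)$. In the second case take a logarithmic field $\xi$ tangent to $\overline x$ with $\omega(\xi)=1$. In both cases $\beta=L_\xi\omega$ has zero residues at $x$. ∎

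The space of valuations of the function field that have a centre on $X$ is compact for the constructible topology. Suppose that every such valuation has a controlled centre on some model. Then finitely many constructible sets of controlled points, in finitely many models, contain centres of all valuations. On a model dominating these, every point is controlled. It therefore remains to prove the following.

**Proposition 7.1.3.** *Every valuation $v$ has a controlled centre on some model.*

### 7.2. Limit rings

Let $w_0$ be the finest coarsening of $v$ whose centre $y$ lies outside $\Sigma$. By Abhyankar's inequality there are finitely many valuations $w$ between $w_0$ and $v$. For each of them, let $x_w$ be its centre on a variable model, and let $\mathcal O_w$ be the intersection of its valuation ring with $\mathcal O_y$. Let $\mathfrak m_w$ be the maximal ideal of $\mathcal O_w$.

A function $f$ regular at the centre of $w$ in $X$ is a unit of $\mathcal O_y$ exactly when $w(f)\le j\,w(I)$ for some $j$. Principalizing ideals of the form $(f,f')+I^j$, we obtain two facts:

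- $\mathcal O_w$ is the union of the local rings at the points $x_w$;
- each unit of $\mathcal O_y$ is, at $x_w$ on high models, a unit times a Laurent monomial in the equations of $D$.

Consequently the union $\Omega_w$ of the modules $\Omega_{x_w}(\log D)$ is the $\mathcal O_w$-module generated by the forms $d\log f$, $f\in\mathcal O_y^*$. In particular $\Omega_w=\mathcal O_w\Omega_v$. Put
$$N_w=\mathfrak m_w\Omega_w+\mathcal O_w\,d\mathfrak m_w.$$
For a unit $h$ we have $h\,df=d(hf)-hf\,d\log h$. It follows that $N_w\subset\Omega_v$, and likewise $N_w\subset N_{w'}$ when $w'$ is finer than $w$.

**Lemma 7.2.1.** *Let $\beta$ be a 1-form regular at $y$ with $d\beta\in\Lambda^2\Omega_v$. Then $\beta-dG\in\Omega_v$ for some $G\in\mathcal O_y$. If $G\notin\mathcal O_v$, then $1/G\in\mathfrak m_v$.*

*Proof.* On a high model, $d\beta$ is logarithmic at $x_v$ and $\beta$ has poles only along $D$. Suppose that $\beta$, written in a logarithmic basis, has a pole of order $j\ge1$ along $\{t_1=0\}$. Let $\xi=t_1\partial/\partial t_1$. Cartan's formula shows that $\beta+\frac1j\,d(\beta(\xi))$ has a pole of smaller order along this component, and no larger poles along the others. Iterating gives $G$. The last assertion holds because $\mathfrak m_y\subset\mathcal O_v$. ∎

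### 7.3. The case of an infinitely small form

**Lemma 7.3.1.** *Let $w\ne v$. Suppose that $\mathcal F$ is defined by a form $\omega$ with $\mathcal O_w\,\omega\subset\Omega_v$. Suppose also that, at $x_w$ on some model, there is a logarithmic field $\xi$ such that $\omega(\xi)=1$, $\omega$ is logarithmic, and $L_\xi\omega$ has zero residues. Then $v$ has a controlled centre.*

*Proof.* Put $\beta=L_\xi\omega$. Since $w\ne v$, we have $\mathcal O_w\,\omega\subset\mathfrak m_v\Omega_v$. Since $L_\xi^2\omega\in\mathcal O_w\Omega_v$, formula (8) gives $d\beta\in\mathfrak m_v\Lambda^2\Omega_v$. Apply Lemma 7.2.1. If $G\notin\mathcal O_v$, then condition (b) holds on high models.

Otherwise, on a high model, $\beta$ is logarithmic at $x_v$ and $d\beta$ vanishes there. The residues of $\beta$ then have zero differential on $\overline{x_v}$, so they are complex constants. Those along the components through $x_w$ are zero.

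Let $\epsilon$ be a high power of the product of the equations of the other components through $x_v$. It is a unit of $\mathcal O_w$, so $\omega/\epsilon\in\Omega_v$. Moreover
$$d(\omega/\epsilon)=(\omega/\epsilon)\wedge(\beta+d\log\epsilon),$$
and the residues of $\beta+d\log\epsilon$ have non-negative real parts. So (a) holds on high models. ∎

### 7.4. Proof of Proposition 7.1.3

Let $\omega$ be a generator of $\mathcal F$ at the regular point $y$. If $w_0=v$, then $y$ is controlled by (8). Assume $w_0\ne v$.

If $\omega$ restricts to zero on $\overline y$, then $\omega\in N_{w_0}$, so $\mathcal O_y\,\omega\subset\Omega_v$. No component of $D$ passes through $y$, and Lemma 7.3.1 applies with $w=w_0$. Otherwise the following property holds for $w=w_0$.

> $(*)_w$ After multiplication by a unit of $\mathcal O_y$,
> $$\omega\equiv\sum a_i\,d\log t_i+\sum b_j\,df_j\pmod{N_w}.$$
> Here $a_i,b_j,f_j\in\mathcal O_w$, and some $a_i$ or $b_j$ is a unit. The $t_i\in\mathcal O_y^*$ have $\mathbb Q$-independent $w$-values. The $f_j$ have independent differentials on $\overline{x_w}$ on high models.

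Take the finest $w$ for which $(*)_w$ holds.

*First case: some $a_i$ is a unit.* On a high model, $\omega$ has a non-zero residue at $x_w$. Normalize $\omega$ as in Lemma 7.1.2. Then $d\omega=\omega\wedge\beta$ with $\beta\in\mathfrak m_w\Omega_w\subset\mathfrak m_v\Omega_v$, and $d\omega\in\mathfrak m_w\Lambda^2\Omega_w\subset\Lambda^2\Omega_v$. By Lemma 7.2.1, $\omega-dG\in\Omega_v$.

If $G\in\mathcal O_v$, then $\omega\in\Omega_v$, and (a) holds on high models with zero residues. Otherwise $\omega/G\equiv d\log G\pmod{\mathfrak m_v\Omega_v}$. This form has a non-zero residue at $x_v$ on high models, and Lemma 7.1.2 applies.

*Second case: no $a_i$ is a unit.* On a high model, $\omega$ has zero residues at $x_w$ and restricts to a non-zero integrable form $\overline\omega$ on $\overline{x_w}$. If $w=v$, Lemma 7.1.2 applies.

Otherwise let $w'$ be the next finer valuation. By Abhyankar's inequality, we can choose the model so that the residue field of $\mathcal O_w$ is algebraic over the function field $K$ of $\overline{x_w}$. Then $w'$ induces a non-trivial absolute value on $K$. By Noether normalization, $K$ is a field of the type studied in Section 6.

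Any expression of $\overline\omega$ in terms of elements of $K$ lifts to an expression of $\omega$ modulo $N_w$. If $\|\overline\omega\|>0$, Proposition 6.1.1 writes $\overline\omega$, up to a factor, as $\sum c_ie_i$ with $\max|c_i|=1$, plus a form of norm less than $1$. Lifting this expression gives $(*)_{w'}$, against the choice of $w$.

Hence $\|\overline\omega\|=0$. Lifting now gives $\omega/c\in\Omega_{w'}$ for units $c$ of $\mathcal O_w$ of arbitrarily small absolute value. Therefore
$$\mathcal O_w\,\omega\subset\mathfrak m_{w'}\Omega_{w'}\subset\Omega_v.$$
Choose a logarithmic field $\xi$ tangent to $\overline{x_w}$ with $\omega(\xi)=1$. Then $L_\xi\omega$ has zero residues at $x_w$, and Lemma 7.3.1 applies.

This proves Proposition 7.1.3, hence Theorem 4.0.2, and completes the proofs of Theorems I and II. ∎
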